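\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\wh}{\widehat}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Circular maximal estimates and local smoothing for arbitrary convex curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove three results about dilates of a convex curve with no smoothness. The first concerns the associated maximal function. If the Fourier transform of arclength decays with exponent $a>1/4$, this operator is bounded on $L^p$ for $p>1/a$, and the threshold is sharp. The case $a=1/2$ answers Stein's question for all convex curves and removes the smoothness hypothesis from Bourgain's theorem.

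The second result shows that the rule $p>1/a$, conjectured by Iosevich and Sawyer for smooth hypersurfaces, is false for convex curves in general. For each $a<1/6$ there is a curve with this decay whose maximal function is unbounded on every $L^p$, $p<\infty$.

The third result is the local smoothing estimate of Guth, Wang and Zhang for every norm on the plane, with a uniform constant and a polylogarithmic loss in $L^4$. It gives the cone multiplier theorem for all convex cones in $\R^3$. The upper bounds rest on the ordered superorthogonality of Cushman, Demeter and Wu.
\end{abstract}

\maketitle

\section{Introduction}

Cushman, Demeter and Wu \cite{CDW} recently derived the reverse square function estimate for the light cone from a sign pattern: the linear relation among four ordered vectors on the cone alternates. No rescaling enters their argument. We use this feature to treat convex curves that need not resemble a parabola at any scale.

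Let $K$ be a compact convex subset of the closed unit disc, with nonempty interior. Let $\sigma$ be arclength on $\Gamma=\partial K$, and put
\[
 A_tf(x)=\int_\Gamma f(x+ty)\,d\sigma(y),\qquad Mf=\sup_{t>0}|A_tf|.
\]
Bourgain \cite{Bo} proved that $M$ is bounded on $L^p(\R^2)$ for $p>2$ when $\Gamma$ is smooth and positively curved. It is a long-standing problem to decide how far such bounds follow from the decay estimate
\begin{equation}\label{decay}
 |\wh\sigma(\xi)|\leq B|\xi|^{-a}
\end{equation}
alone. For $a>1/2$ a general theorem of Rubio de Francia \cite{RdF} applies, but no convex curve has such decay. Stein for $a=1/2$, and Iosevich and Sawyer \cite{IS} for $a<1/2$, conjectured that \eqref{decay} gives boundedness for $p>1/a$.

These conjectures were formulated for smooth hypersurfaces. They are known for smooth convex curves \cite{Io,ISS}, and Oh \cite{Oh} proved Stein's conjecture for smooth hypersurfaces in all dimensions; see also \cite{IKM}. For general convex curves, lacunary dilations are studied in \cite{SW}. To our knowledge the question for all dilations was open, even for $a=1/2$. Our first result answers it for $a>1/4$.

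\begin{theorem}\label{thm-max}
Let $1/4<a\leq1/2$, and suppose that \eqref{decay} holds. Then, for $p>1/a$ and Schwartz functions $f$,
\[
 \|Mf\|_p\leq C_{a,B,p}\|f\|_p.
\]
The constant has no further dependence on $K$.
\end{theorem}

Condition \eqref{decay} says that caps of depth $v$ have length $O(v^a)$; see Lemma~\ref{cap-lem}. It holds with $a=1/2$ for every intersection of discs of a fixed radius, and so for every body of constant width. Such curves may have a dense set of corners. Below $L^4$, the theorem identifies the critical exponent of every convex curve surrounding the origin.

\begin{corollary}\label{cor-iff}
Suppose that $0$ is an interior point of $K$, and let $2\leq q<4$. Then $M$ is bounded on $L^p$ for all $p>q$ if and only if, for each $0<a<1/q$, \eqref{decay} holds with some $B$.
\end{corollary}

The proof also extends Wolff's theorem on unions of circles \cite{Wo}, which is the case of the circle with $a=1/2$ in the next statement. Related results for $C^2$ families of curves are in \cite{PYZ}.

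\begin{corollary}\label{cor-union}
Under the hypotheses of Theorem~\ref{thm-max}, let $Z\subset\R^2\times[1,2]$ be a compact set of Hausdorff dimension greater than $3-4a$. Then $\bigcup_{(x,t)\in Z}(x+t\Gamma)$ has positive area.
\end{corollary}

\subsection{Failure for slow decay}

Some lower bound on $a$ is necessary in Theorem~\ref{thm-max}. The obstruction is arithmetic, and it does not occur for smooth curves.

\begin{theorem}\label{thm-ex}
For each $0<a<1/6$ there is a convex body $K$, with $0$ in its interior, such that \eqref{decay} holds and $M$ is unbounded on $L^p(\R^2)$ for every $1\leq p<\infty$.
\end{theorem}

We do not decide what happens for $1/6\leq a\leq1/4$.

\subsection{Local smoothing for arbitrary convex cones}

Write $e(u)=e^{2\pi iu}$, and let
\[
 \rho(\xi)=\max_{y\in K}y\cdot\xi
\]
be the support function of $K$. Up to a constant factor, each norm on $\R^2$ has this form. We write $m(D)$ for the Fourier multiplier operator with symbol $m(\xi)$.

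\begin{theorem}\label{thm-ls}
Let $R\geq2$, and let $f$ be a Schwartz function with $\wh f$ supported in $\{|\xi|\leq R\}$. Then, with an absolute constant $C$,
\begin{equation}\label{ls4}
 \|e(t\rho(D))f\|_{L^4(\R^2\times[-1,1])}\leq C(\log 2R)^C\|f\|_4.
\end{equation}
For $2\leq p<\infty$, $\varepsilon>0$ and $s(p)=\max(0,\frac12-\frac2p)$,
\begin{equation}\label{lsp}
 \|e(t\rho(D))f\|_{L^p(\R^2\times[-1,1])}\leq C_{p,\varepsilon}R^{s(p)+\varepsilon}\|f\|_p.
\end{equation}
Both constants are independent of $K$.
\end{theorem}

For the Euclidean norm, \eqref{lsp} is Sogge's local smoothing conjecture in the plane, proved by Guth, Wang and Zhang \cite{GWZ}. The exponent $s(p)$ is sharp in that case, so no norm is worse than the Euclidean one. The Euclidean theorem has recently been extended to higher dimensions (see \cite{Wa}) and to operator-valued waves \cite{LL}. For rough $\rho$, earlier work includes Cladek's fixed-time estimates \cite{Cl} and Roy's uniform decoupling for convex curves \cite{Roy}.

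\begin{corollary}\label{cor-cone}
Let $\rho$ be the Minkowski functional of any bounded convex open set $\Omega\subset\R^2$ containing $0$, and let $\beta\in C_c^\infty((0,2))$. Then $\beta(\tau)(\tau-\rho(\xi))_+^\alpha$ is a Fourier multiplier of $L^p(\R^3)$ whenever
\[
 1<p<\infty,\qquad \alpha>\max\big(0,\,2\big|\tfrac1p-\tfrac12\big|-\tfrac12\big).
\]
\end{corollary}

This is the conical counterpart of the theorem of Seeger and Ziesler \cite{SZ} that Bochner--Riesz means of an arbitrary planar convex domain are bounded in the range known for the disc.

\subsection{Motivation and organization}

For a smooth positively curved $\Gamma$, stationary phase writes $A_t$ as a sum of two half-wave propagators. For a rough curve this description fails, because a corner radiates in all directions. We instead decompose both $A_t$ and $e(t\rho(D))$ into averages of sums of pure translations,
\[
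 \sum_I f_I(x+ty_I),
\]
where $f_I$ has frequencies in a sector and $y_I\in\Gamma$. Once the sectors are sorted by their aperture and by the length of the corresponding arc of $\Gamma$, convexity alone gives the alternating sign pattern.

The abstract inequality and the determinant argument come from \cite{CDW}. The passage from a square function to local smoothing, through a maximal function along light rays, follows Mockenhaupt, Seeger and Sogge \cite{MSS}. Sorting the pieces of a convex curve by size goes back to \cite{SZ}. The counterexample uses rational tangent lines, in the spirit of Jarn\'ik's polygons, and a generic shear like the one in \cite{LR}.

Section~\ref{sec-geo} contains the geometry, and Section~\ref{sec-sum} estimates the sums of translations. Section~\ref{sec-ls} proves Theorem~\ref{thm-ls} and Corollary~\ref{cor-cone}. Section~\ref{sec-max} proves Theorem~\ref{thm-max} and its corollaries. The counterexample is in Section~\ref{sec-ex}.

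We write $X\ll Y$ for $X\leq CY$. The constant $C$ is absolute unless a dependence is indicated, and it may change from line to line.

\subsection{AI usage}
This paper was written by Claude, an AI system. The proofs have not been machine-checked.

\section{The geometry for convex cones}\label{sec-geo}

\subsection{Arcs and caps}

Put $n(\omega)=(\cos\omega,\sin\omega)$ and $T(\omega)=(-\sin\omega,\cos\omega)$. The face of $K$ with outer normal $n(\omega)$ is a point or a segment. Let $Y(\omega)$ be its first point in the counterclockwise order. For $J=[\alpha,\beta)$, let $\Gamma_J$ be the arc from $Y(\alpha)$ to $Y(\beta)$. At almost every point of $\Gamma_J$, the unit tangent is $T(\omega)$ for some $\omega\in J$.

For $k\geq10$, put $\theta=\theta_k=2\pi2^{-k}$, and let $\cD_k$ be the partition of $\R/2\pi\Z$ into the intervals $[j\theta,(j+1)\theta)$. For $I\in\cD_k$, let $cI$ be the concentric interval of length $c\theta$, and let $I^*$ be the closure of $7I$. Let $\Gamma_I^*$ be the union of the faces with normal angle in $I^*$, and let $\Delta_I$ be its length. For $\Delta\in2^{\Z}$, define
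\[
 \cD_k(\Delta)=\{I\in\cD_k:\Delta/2<\Delta_I\leq\Delta\}.
\]
Since $\Gamma$ has length at most $2\pi$, this family is empty for $\Delta>8$, and
\begin{equation}\label{count}
 \#\cD_k(\Delta)\ll\min(\theta^{-1},\Delta^{-1})\leq(\theta\Delta)^{-1/2}.
\end{equation}

If $\arg\xi\in\bar I$, then $\rho(\xi)=\xi\cdot y'$ for some $y'\in\Gamma_I^*$. Also $|\xi\cdot T(\omega)|\leq4\theta|\xi|$ for $\omega\in I^*$. Integrating along $\Gamma_I^*$ gives
\begin{equation}\label{depth}
 0\leq\rho(\xi)-\xi\cdot y\leq4\theta\Delta_I|\xi|
 \qquad(y\in\Gamma_I^*,\ \arg\xi\in\bar I).
\end{equation}

The following equivalence is classical. Let
\[
 \Lambda(v)=\sup_\omega\,\sigma\{y\in\Gamma:\rho(n(\omega))-y\cdot n(\omega)\leq v\}.
\]

\begin{lemma}\label{cap-lem}
Let $0<a\leq1/2$. If \eqref{decay} holds, then $\Lambda(v)\ll Bv^a$ for all $v>0$. Conversely, $|\wh\sigma(\xi)|\ll\Lambda(1/|\xi|)$.
\end{lemma}

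\begin{proof}
Choose a Schwartz function $\phi\geq\mathbf 1_{[-1,1]}$. For a unit vector $n$ and $c\in\R$,
\[
 \int\phi\Big(\frac{y\cdot n-c}{v}\Big)d\sigma(y)
 \leq\int|\wh\phi(r)|\,|\wh\sigma(rn/v)|\,dr\ll Bv^a.
\]

For the converse, write $\xi=\lambda n$ with $|n|=1$. Remove the faces with normals $\pm n$, and cut the two remaining arcs where $|n\cdot T|$ is largest. This leaves at most four arcs. Each starts at one of the two faces, and $|n\cdot T|$ is nondecreasing along it. The part of such an arc within height $1/\lambda$ of its starting point has length $\ell\leq\Lambda(1/\lambda)$. On the rest, $|\xi\cdot T|\geq1/\ell$, and the first derivative test bounds the integral by $O(\ell)$.
\end{proof}

\subsection{Determinants for three vectors}

For $I\in\cD_k(\Delta)$, consider the thickened piece of the cone
\[
 \Pi_I=\{(\xi,\tau):\xi\neq0,\ \arg\xi\in\bar I,\
 |\tau-\rho(\xi)|\leq6\theta\Delta|\xi|\}.
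\]

\begin{lemma}\label{det-lem}
The family $\cD_k(\Delta)$ splits into at most $640$ subfamilies with the following properties. Each lies in a quarter of the circle, and its intervals $I^*$ are pairwise disjoint. If $I_1<I_2<I_3$ belong to one subfamily and $\zeta_j\in\Pi_{I_j}$, then $\det[\zeta_1\ \zeta_2\ \zeta_3]>0$.
\end{lemma}

\begin{proof}
Split the circle into four quarters. After a rotation we may consider only the intervals contained in $[-\pi/4,\pi/4)$. List them in increasing order, and take a residue class of indices modulo $160$. Between any two selected intervals there is then an interval $J\in\cD_k(\Delta)$ such that $J^*$ is at distance at least $76\theta$ from both.

The function $\psi(s)=\rho(1,s)$ is convex. Its subgradients at $s=\tan\omega$ are the second coordinates of the points of the face with normal $n(\omega)$. Since $J^*\subset[-\pi/3,\pi/3]$, the measure $\psi''$ satisfies
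\begin{equation}\label{mass}
 \psi''(\tan J^*)\geq\Delta_J/2>\Delta/4.
\end{equation}

Write $\zeta_j=r_j(1,s_j,h_j)$, with $r_j>0$ and $|h_j-\psi(s_j)|\leq9\theta\Delta$. Set $d_1=s_2-s_1$ and $d_2=s_3-s_2$. The determinant equals
\[
 r_1r_2r_3d_1d_2\Big(\frac{h_3-h_2}{d_2}-\frac{h_2-h_1}{d_1}\Big).
\]
If each $h_j$ is replaced by $\psi(s_j)$, the expression in parentheses is at least
\[
 \frac1{d_1}\int_{(s_1,s_2)}(s-s_1)\,d\psi'(s)
 +\frac1{d_2}\int_{(s_2,s_3)}(s_3-s)\,d\psi'(s)
 \geq19\theta\Delta\Big(\frac1{d_1}+\frac1{d_2}\Big).
\]
Here we applied \eqref{mass} to one interval $J$ in each gap, and used that the tangent function does not decrease distances. The replacement changes the expression by at most $18\theta\Delta(1/d_1+1/d_2)$. The determinant is therefore positive.
\end{proof}

\subsection{Four ordered vectors}

Let $I_1<I_2<I_3<I_4$ belong to one subfamily, and let $\zeta_j\in\Pi_{I_j}$. By Lemma~\ref{det-lem} these vectors span $\R^3$, so they satisfy only one linear relation up to a scalar. By Cramer's rule its coefficients are the four $3\times3$ minors, taken with alternating signs. All four minors are positive. As in \cite[Section~3]{CDW}, it follows that
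\begin{equation}\label{forbid}
 \zeta_1+\zeta_2\neq\zeta_3+\zeta_4,\qquad
 \zeta_1+\zeta_4\neq\zeta_2+\zeta_3.
\end{equation}

\section{Sums of translated sectors}\label{sec-sum}

\subsection{Known estimates}

The main input is the following inequality.

\begin{theorem}[{\cite[Theorem~1.1]{CDW}}]\label{thm-cdw}
Let $g_1,\ldots,g_N$ be $L^4$ functions on a measure space. Assume that
\[
 \int g_ig_j\overline{g_kg_l}=\int g_ig_l\overline{g_jg_k}=0
 \qquad\text{whenever }i<j<k<l.
\]
Then $\|\sum_jg_j\|_4\ll(1+\log N)^2\|(\sum_j|g_j|^2)^{1/2}\|_4$.
\end{theorem}

Let $P_I$ be the Fourier projection onto the sector $\{\arg\xi\in I\}$. It is a product of two half-plane projections, so it is bounded on $L^q(\R^2)$ for $1<q<\infty$, uniformly in $I$. We also use two theorems of C\'ordoba. The first \cite{Co2} is
\begin{equation}\label{sector}
 \Big\|\Big(\sum_{I\in\cD_k}|P_If|^2\Big)^{1/2}\Big\|_4\ll k^C\|f\|_4.
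\end{equation}
The second \cite{Co1} says that, for each fixed $r>0$, the centered maximal operator over $r\times r\theta_k$ rectangles in all directions has norm $O(k^C)$ on $L^2(\R^2)$.

Fix $\lambda>0$. We say that $f$ has \emph{frequency $\lambda$} if it is a Schwartz function with $\wh f$ supported in $\{\lambda/2\leq|\xi|\leq2\lambda\}$. Let $\omega_I$ be the center of $I\in\cD_k$. A \emph{symbol adapted to $I$} is a smooth function $b$ on $\{\lambda/4<|\xi|<4\lambda,\ \arg\xi\in2I\}$ such that
\[
 \big|(\lambda n(\omega_I)\cdot\nabla)^i(\lambda\theta T(\omega_I)\cdot\nabla)^jb\big|\ll1
 \qquad(i+j\leq6).
\]
For $\omega\in I^*$, the functions
\begin{equation}\label{symbols}
 \frac{\xi\cdot n(\omega)}{\lambda},\qquad
 \frac{\xi\cdot T(\omega)}{\lambda\theta},\qquad
 \text{and, if }\dist(\omega,I)\geq\theta,\quad
 \frac{\lambda\theta}{\xi\cdot T(\omega)}
\end{equation}
are such symbols. So are products of boundedly many of them.

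Let $f$ have frequency $\lambda$, and let $b_I$ be adapted to $I$. Inserting a smooth cutoff, we can write $b_I(D)P_If=\kappa_I*P_If$, where
\[
 |\kappa_I(x)|\ll\lambda^2\theta\big(1+\lambda|x\cdot n(\omega_I)|+\lambda\theta|x\cdot T(\omega_I)|\big)^{-6}.
\]
In particular,
\begin{equation}\label{single}
 \|b_I(D)P_If\|_q\ll_q\|f\|_q\qquad(1<q<\infty).
\end{equation}
Moreover, $|\kappa_I*P_If|^2\ll|\kappa_I|*|P_If|^2$, and $|\kappa_I|$ is bounded by a geometrically convergent sum of averages over dilates of one rectangle of eccentricity $\theta$. Testing against an $L^2$ function and using both theorems of C\'ordoba, we get
\begin{equation}\label{vector}
 \Big\|\Big(\sum_{I\in\cD_k}|b_I(D)P_If|^2\Big)^{1/2}\Big\|_4\ll k^C\|f\|_4.
\end{equation}

\subsection{A maximal function along light rays}

The next lemma uses only the fact that a line through the interior of $K$ meets $\Gamma$ twice.

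\begin{lemma}\label{ray-lem}
Let $y_1,\ldots,y_N$ be points of $\Gamma$ in counterclockwise order, with consecutive repetitions allowed. Let $w$ be a Schwartz function on $\R$, let $L>0$, and put
\[
 R_jG(x)=\int G(x-ty_j,t)\,w(t/L)\,dt.
\]
Then $\|\max_j|R_jG|\|_{L^2(\R^2)}\ll_wL^{1/2}(1+\log N)\|G\|_{L^2(\R^3)}$.
\end{lemma}

\begin{proof}
By scaling, take $L=1$. Let $\wh G(\eta,t)$ be the Fourier transform in $x$, and set
\[
 \Phi_\eta(b)=\int\wh G(\eta,t)w(t)e(-tb)\,dt.
\]
Then $\wh{R_jG}(\eta)=\Phi_\eta(\eta\cdot y_j)$, and
\[
 \int_\R\big(|\Phi_\eta|^2+|\Phi_\eta'|^2\big)\ll_w\int|\wh G(\eta,t)|^2\,dt.
\]
For $b<b'$ we have
\[
 |\Phi_\eta(b')-\Phi_\eta(b)|^2\ll\int_b^{b'}\big(|\Phi_\eta|^2+|\Phi_\eta'|^2\big).
\]
This follows from Cauchy--Schwarz if $b'-b\leq1$, and from the Sobolev inequality on unit intervals otherwise.

Let $j_1<j_2<\cdots$ be any indices. If $b$ lies strictly between $\eta\cdot y_{j_i}$ and $\eta\cdot y_{j_{i+1}}$, the line $\eta\cdot y=b$ passes through the interior of $K$ and meets the open arc from $y_{j_i}$ to $y_{j_{i+1}}$. This happens for at most two values of $i$. Plancherel's theorem now gives
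\[
 \sum_i\|R_{j_{i+1}}G-R_{j_i}G\|_2^2\ll_w\|G\|_2^2.
\]

We finish as in the Rademacher--Menshov theorem. The binary expansion of $j-1$ gives
\[
 \max_j|R_jG|\leq|R_1G|+\sum_{1\leq2^m<N}\Big(\sum_i|R_{1+(i+1)2^m}G-R_{1+i2^m}G|^2\Big)^{1/2}.
\]
Each term on the right has $L^2$ norm $O_w(\|G\|_2)$.
\end{proof}

\subsection{The main estimate}

We call $m_I(\xi,t)$ a \emph{wave symbol for $I$} if
\[
 m_I(\xi,t)=\mathbb E\big[b(\xi)\,e(t\xi\cdot y)\big],
\]
where $(b,y)$ is a random pair consisting of a symbol $b$ adapted to $I$ and a point $y\in\Gamma_I^*$. The law of this pair does not depend on $(\xi,t)$.

\begin{proposition}\label{main-prop}
Let $f$ have frequency $\lambda>0$, and put $H=\lambda\theta_k\Delta$. For each $I\in\cD_k(\Delta)$, let $m_I$ be a wave symbol for $I$. Then
\[
 \Big\|\sum_{I\in\cD_k(\Delta)}m_I(D,t)P_If\Big\|_{L^4(\R^2\times[-4,4])}
 \ll k^C\max(1,H^{-1/4})\|f\|_4.
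\]
\end{proposition}

\begin{proof}
Choose the pairs $(b_I,y_I)$ independently. By Minkowski's inequality it suffices to treat one fixed choice. We may also restrict $I$ to one subfamily from Lemma~\ref{det-lem}. The points $y_I$ are then in counterclockwise order.

Put $h_I=b_I(D)P_If$ and $L=\max(1,H^{-1})$. Fix a Schwartz function $\chi$ with $|\chi|\geq1$ on $[-4,4]$ and with $\wh\chi$ supported in $[-1,1]$. Define
\[
 g_I(x,t)=\chi(t/L)\,h_I(x+ty_I).
\]
The Fourier transform of $g_I$ is bounded and compactly supported. On its support, $\arg\xi\in\bar I$ and
\[
 |\tau-\xi\cdot y_I|\leq L^{-1}\leq H\leq2\theta\Delta|\xi|.
\]
By \eqref{depth}, this support lies in $\Pi_I$. Hence \eqref{forbid} and Plancherel's theorem verify the hypothesis of Theorem~\ref{thm-cdw}. We obtain
\[
 \Big\|\sum_Ig_I\Big\|_4\ll k^2\Big\|\sum_I|g_I|^2\Big\|_2^{1/2}.
\]

Let $G\geq0$ satisfy $\|G\|_{L^2(\R^3)}=1$, and take $w=|\chi|^2$ in Lemma~\ref{ray-lem}. Using also \eqref{vector},
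\[
 \int_{\R^3}\sum_I|g_I|^2G=\int_{\R^2}\sum_I|h_I|^2R_IG
 \leq\Big\|\sum_I|h_I|^2\Big\|_2\big\|\max_IR_IG\big\|_2
 \ll k^CL^{1/2}\|f\|_4^2.
\]
Thus $\|\sum_Ig_I\|_4\ll k^CL^{1/4}\|f\|_4$. Since $|\chi(t/L)|\geq1$ on $[-4,4]$, the proposition follows.
\end{proof}

\section{Proof of the local smoothing estimates}\label{sec-ls}

\subsection{Proof of Theorem \ref{thm-ls}}

For $I\in\cD_k$, let $Y_I$ be the value of $Y$ at the left endpoint of $I$. Define
\[
 U_kf(x,t)=\sum_{I\in\cD_k}P_If(x+tY_I).
\]
By \eqref{depth}, $U_kf(\cdot,t)$ tends to $e(t\rho(D))f$ in $L^2$ as $k\to\infty$, uniformly for $|t|\leq1$. The operator $U_{10}$ is bounded on $L^q$ for $1<q<\infty$ at each time. It remains to estimate the differences $U_k-U_{k-1}$ for $k\geq11$.

Let $f$ have frequency $\lambda>0$. If $I'\in\cD_{k-1}$ is the parent of $I\in\cD_k$, the symbol of $U_k-U_{k-1}$ on the sector of $I$ is
\[
 q_I(\xi,t)=e(t\xi\cdot Y_I)-e(t\xi\cdot Y_{I'}).
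\]
Both points lie in $\Gamma_I^*$, so $q_I=0$ if $\Delta_I=0$. Let $I\in\cD_k(\Delta)$ and $H=\lambda\theta\Delta$. If $H\geq1$, we use that $q_I$ is a difference of two wave symbols. If $H<1$, we integrate along the arc from $Y_{I'}$ to $Y_I$, which has length at most $\Delta$:
\[
 q_I(\xi,t)=2\pi itH\cdot\frac1\Delta\int_{Y_{I'}}^{Y_I}\frac{\xi\cdot T}{\lambda\theta}\,e(t\xi\cdot y)\,d\sigma(y).
\]
By \eqref{symbols}, this is $tH$ times a wave symbol. Proposition~\ref{main-prop} therefore gives
\begin{align*}
 \|(U_k-U_{k-1})f\|_{L^4(\R^2\times[-1,1])}
 &\ll k^C\sum_{\Delta\leq8}\min(1,H^{3/4})\|f\|_4\\
 &\ll k^C\log(2+\lambda)\min\big(1,(\lambda\theta_k)^{3/4}\big)\|f\|_4.
\end{align*}
The sum of these coefficients over $k$ is $O((\log2\lambda)^C)$ for $\lambda\geq1$, and $O(\lambda^{3/4})$ for $\lambda<1$. Decomposing a general $f$ into pieces of dyadic frequency $\lambda\leq2R$, we obtain \eqref{ls4}.

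For $1<q<\infty$, use instead the triangle inequality with \eqref{count} and \eqref{single}. For $f$ of frequency $\lambda$ and $|t|\leq1$, this gives
\begin{align*}
 \|(U_k-U_{k-1})f(\cdot,t)\|_q
 &\ll_q\sum_{\Delta\leq8}(\theta\Delta)^{-1/2}\min(1,H)\|f\|_q\\
 &\ll\lambda^{1/2}\min\big(1,(\lambda\theta_k)^{1/2}\big)\|f\|_q.
\end{align*}
After summing in $k$ and $\lambda$, the left side of \eqref{lsp} with $p=q$ is $O_q(R^{1/2}\log(2R)\|f\|_q)$.

Finally, compose the propagator with a smooth cutoff to $|\xi|\ll R$. Interpolating \eqref{ls4} with the $L^2$ bound proves \eqref{lsp} for $p\leq4$. Interpolating it with the last estimate, for $q$ large in terms of $p$ and $\varepsilon$, proves \eqref{lsp} for $p>4$. \qed

\subsection{Proof of Corollary \ref{cor-cone}}

By duality, let $p\geq2$. The function $\rho$ is the support function of the polar body of $\Omega$. After a dilation in $\xi$, that body lies in the unit disc. Write the multiplier as
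\[
 \beta(\tau)\,\beta_0(\xi)\,\phi(\tau-\rho(\xi)),
\]
where $\beta_0\in C_c^\infty(\R^2)$ equals $1$ on $2\Omega$, and $\phi(v)$ is $v_+^\alpha$ times a smooth cutoff equal to $1$ on $[0,2]$. Then $|\wh\phi(u)|\ll_\alpha(1+|u|)^{-1-\alpha}$. The factor $\beta(\tau)$ is a bounded multiplier. The other two factors give the operator
\[
 F\longmapsto\int\wh\phi(u)\,e(-u\rho(D))\beta_0(D)F(\cdot,t+u)\,du.
\]

Consider the part where $R\leq1+|u|<2R$, with $R\geq1$ dyadic. Apply H\"older's inequality in $u$, and substitute $t'=t+u$. Up to a constant, the $p$th power of the $L^p(\R^3)$ norm of this part is at most
\[
 R^{-\alpha p-1}\int_\R\int_{|u|\leq2R}\|e(-u\rho(D))\beta_0(D)F(\cdot,t')\|_p^p\,du\,dt'.
\]
By \eqref{lsp} and scaling, this is $O(R^{p(s(p)+\varepsilon-\alpha)}\|F\|_p^p)$, with a constant independent of $R$. Since $\alpha>s(p)$, the parts can be summed. \qed

\section{Proof of Theorem \ref{thm-max}}\label{sec-max}

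Throughout this section, \eqref{decay} holds with $1/4<a\leq1/2$, except in the necessity part of Corollary~\ref{cor-iff}. Implicit constants may depend on $a$, $B$ and $p$.

\subsection{The space-time estimate}

\begin{proposition}\label{avg-prop}
If $f$ has frequency $\lambda\geq1$, then
\[
 \|A_tf\|_{L^4(\R^2\times[1/2,4])}\ll\lambda^{-a}(\log2\lambda)^C\|f\|_4.
\]
\end{proposition}

\begin{proof}
For an interval $J=[\alpha,\beta)$, put
\[
 \mu_J(\xi,t)=\int_{\Gamma_J}e(t\xi\cdot y)\,d\sigma(y).
\]
Suppose that $\xi\cdot T(\omega)\neq0$ on $\bar J$ and $t\neq0$. We claim that
\begin{equation}\label{parts}
 2\pi it\,\mu_J(\xi,t)=\bigg[\frac{e(t\xi\cdot Y(\omega))}{\xi\cdot T(\omega)}\bigg]_{\omega=\alpha}^{\omega=\beta}
 -\int_\alpha^\beta\frac{\xi\cdot n(\omega)}{(\xi\cdot T(\omega))^2}\,e(t\xi\cdot Y(\omega))\,d\omega.
\end{equation}
Indeed, $\omega\mapsto e(t\xi\cdot Y(\omega))$ is left continuous and has bounded variation. Its Stieltjes measure is $2\pi it\,\xi\cdot T(\omega)$ times the image of $e(t\xi\cdot y)\,d\sigma(y)$ under the normal angle map. Dividing by the smooth function $\xi\cdot T(\omega)$ and integrating by parts gives \eqref{parts}. No regularity of $\Gamma$ is needed.

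For each $\xi\neq0$, let $I_k\in\cD_k$ contain $\arg\xi$. We split the range of normal angles into $3I_{10}$, its antipode $3I_{10}+\pi$, and the rest.

On the rest, $|\xi\cdot T(\omega)|\gg\lambda$. For each of the boundedly many choices of $I_{10}$, formula \eqref{parts} writes this part of the symbol of $A_t$ as $(t\lambda)^{-1}$ times a bounded superposition of translations multiplied by adapted symbols. By \eqref{single}, it contributes $O(\lambda^{-1}\|f\|_4)$.

The antipodal part is the first part for the body $-K$, with $t$ replaced by $-t$. It therefore suffices to estimate the first part for $1/2\leq|t|\leq4$.

Let $k_1$ be the least integer $k\geq11$ with $8\lambda\theta_k<1$. Then $k_1\ll\log2\lambda$, and
\begin{equation}\label{whitney}
 \mu_{3I_{10}}=\mu_{3I_{k_1}}+\sum_{k=11}^{k_1}\ \sum_{\substack{J\in\cD_k\\J\subset3I_{k-1}\setminus3I_k}}\mu_J.
\end{equation}
The inner sum has three terms. Each $J$ there satisfies $\bar J\subset I_k^*$ and $\dist(J,I_k)\geq\theta_k$.

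Fix $k$, and sort the intervals $I=I_k$ into the families $\cD_k(\Delta)$. Intervals with $\Delta_I=0$ contribute nothing. By \eqref{depth}, $\Gamma_I^*$ lies in a cap of depth $4\theta\Delta$. If $\cD_k(\Delta)$ is nonempty, Lemma~\ref{cap-lem} therefore gives
\begin{equation}\label{short}
 \Delta\ll(\theta\Delta)^a=\lambda^{-a}H^a,\qquad H=\lambda\theta\Delta.
\end{equation}

Suppose first that $H<1$. Directly from its definition, $\mu_J$ is $\Delta$ times a wave symbol for $I$. The same is true of the term $\mu_{3I_{k_1}}$, for which $H<1$ by the choice of $k_1$. By Proposition~\ref{main-prop} and \eqref{short}, the family $\cD_k(\Delta)$ contributes
\[
 \ll k^C\Delta H^{-1/4}\|f\|_4\ll k^C\lambda^{-a}H^{a-1/4}\|f\|_4.
\]

Suppose next that $H\geq1$. By \eqref{parts} and \eqref{symbols}, $\mu_J$ is $(t\lambda\theta)^{-1}$ times a sum of three wave symbols for $I$. Since $(\lambda\theta)^{-1}=\Delta/H$, the family contributes
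\[
 \ll k^C\Delta H^{-1}\|f\|_4\ll k^C\lambda^{-a}H^{a-1}\|f\|_4.
\]

For fixed $k$, the values of $H$ form a geometric progression. Both series converge because $1/4<a<1$. Summing over $k\leq k_1$ completes the proof.
\end{proof}

\subsection{The maximal function}

Let $f$ have frequency $\lambda\geq1$. For each $x$, the bounded function $t\mapsto A_tf(x)$ has spectrum in $[-2\lambda,2\lambda]$. Reproducing it by convolution, we get for $p=2$ and $p=4$
\[
 \sup_{1\leq t\leq2}|A_tf(x)|^p\ll\lambda\int_\R|A_uf(x)|^p\big(1+\lambda\dist(u,[1,2])\big)^{-10}\,du.
\]
Integrate in $x$. For $u\notin[1/2,4]$, use $\|A_uf\|_p\ll\|f\|_p$. For $u\in[1/2,4]$, use \eqref{decay} when $p=2$ and Proposition~\ref{avg-prop} when $p=4$. This gives
\begin{equation}\label{local}
 \Big\|\sup_{1\leq t\leq2}|A_tf|\Big\|_p\ll\lambda^{1/p-a}(\log2\lambda)^C\|f\|_p.
\end{equation}
By interpolation, \eqref{local} holds for $2\leq p\leq4$.

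The rest is the standard Littlewood--Paley argument. Let $1/a<p\leq4$, and let $f$ be a Schwartz function. Write $f_j$ for its smooth Littlewood--Paley piece of frequency $2^j$. For $2^l\leq t\leq2^{l+1}$, the average under $A_t$ of the part of $f$ with frequencies $O(2^{-l})$ is bounded by a constant times the Hardy--Littlewood maximal function $M_{\rm HL}f$. Hence
\[
 Mf\ll M_{\rm HL}f+\sum_{j\geq1}\Big(\sum_{l\in\Z}\sup_{2^l\leq t\leq2^{l+1}}|A_tf_{j-l}|^p\Big)^{1/p}.
\]
Since $p\geq2$, we have $\sum_l\|f_l\|_p^p\ll\|f\|_p^p$. By \eqref{local} and scaling, the $j$th term has $L^p$ norm $O(2^{j(1/p-a)}j^C\|f\|_p)$, which is summable. Interpolation with the trivial $L^\infty$ bound covers $p>4$. This proves Theorem~\ref{thm-max}. \qed

\subsection{The two corollaries}

\begin{proof}[Proof of Corollary \ref{cor-iff}]
For sufficiency, given $p>q$, apply Theorem~\ref{thm-max} with $\max(1/p,1/4)<a<1/q$.

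For necessity, suppose that $M$ is bounded on $L^p$. Fix a unit vector $n$ and $0<v<1$. Let $f\geq0$ be a bump function that equals $1$ on $\{|z|\leq5,\ |z\cdot n|\leq2v\}$ and has $\|f\|_p^p\ll v$. If $|x|\leq3$ and $x\cdot n=-t\rho(n)$ with $1\leq t\leq2$, then $A_tf(x)$ is at least the length of the cap of depth $v$ in direction $n$. These points $x$ fill a set of area $\gg\rho(n)$, and $\rho(n)$ is bounded below because $0$ is interior. Thus $\Lambda(v)=O(v^{1/p})$, and Lemma~\ref{cap-lem} gives \eqref{decay} with $a=1/p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-union}]
By Frostman's lemma, $Z$ carries a probability measure $\nu$ with $\nu(B(z,r))=O(r^s)$ for some $s>3-4a$. If $f$ has frequency $\lambda\geq1$, then $A_tf(x)$ has space-time spectrum in a ball of radius $4\lambda$. The reproducing argument used for \eqref{local}, now in three variables, gives
\[
 \|A_tf(x)\|_{L^4(\nu)}\ll_\nu\lambda^{(3-s)/4-a}(\log2\lambda)^C\|f\|_4.
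\]
The exponent of $\lambda$ is negative, and frequencies $O(1)$ are handled by Bernstein's inequality. So $\|A_tf(x)\|_{L^4(\nu)}\ll_\nu\|f\|_4$ for all Schwartz $f$. If the compact set $\bigcup_Z(x+t\Gamma)$ had area zero, we could take $f=1$ on it with $\|f\|_4$ arbitrarily small. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm-ex}}\label{sec-ex}

Fix $0<a<1/6$. Implicit constants may depend on $a$. A dilation of $K$ affects neither conclusion, so we do not require $K$ to lie in the unit disc.

\subsection{The curve}

For $k\geq1$, let $Q_k$ be a large integer and put $N_k=Q_k^2$. Let $\mathcal F_k$ be the set of reduced fractions $r/q$ with $1\leq q\leq Q_k$ that lie in the middle third of $(2^{-k},2^{1-k})$. These fractions are $N_k^{-1}$-separated. There is a constant $0<c_k<1$ such that, for all large $Q_k$,
\[
 c_kN_k\leq\#\mathcal F_k\leq N_k.
\]
Set
\[
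 h_k=\frac1{40N_k},\qquad\delta_k=h_k^{1/a},\qquad\eta_k=\delta_k/h_k^2.
\]
We take $Q_k$ so large that the intervals $[u-10h_k,u+10h_k]$, $u\in\mathcal F_k$, lie in $(2^{-k},2^{1-k})$, and that
\begin{equation}\label{choice}
 N_k^{\frac1{3a}-2}\geq k^2(k/c_k)^k.
\end{equation}
This is possible because $a<1/6$. The intervals just mentioned are pairwise disjoint as $k$ and $u$ vary. Define
\[
 \gamma(s)=s^2+\sum_{k\geq1}\sum_{u\in\mathcal F_k}(1-\eta_k)\big(h_k^2-(s-u)^2\big)_+.
\]
This function is the supremum of the convex functions
\[
 \eta_ks^2+(1-\eta_k)\max(s^2,\,2us-u^2+h_k^2),
\]
so it is convex. We call $[u-h_k,u+h_k]$ a \emph{flat piece}. On it,
\begin{equation}\label{flat}
 |\gamma(s)-(2us-u^2+h_k^2)|\leq\delta_k.
\end{equation}
The absolutely continuous part of $\gamma''$ is at least $2\eta_k$ on this piece, and is at least $2$ off the flat pieces. Put
\[
 K_0=\{(s,s'):|s|\leq2,\ \gamma(s)\leq s'\leq8-s^2\}.
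\]
The body $K$ will be $K_0-b$, for a point $b$ of the square $(0,1)\times(2,3)$. This square lies in the interior of $K_0$.

\subsection{Fourier decay}

Let $V\subset[-2,2]$ be an interval. Consider the flat pieces that meet $V$ and have $h_k\leq|V|/20$. Their tenfold dilates are disjoint and lie in an interval of length $3|V|$, so these pieces cover less than half of $V$. Almost everywhere on the rest of $V$ we have $\gamma''\geq2(|V|/20)^{1/a-2}$. Therefore
\[
 \gamma''(V)\gg|V|^{1/a-1}.
\]
If $\gamma$ is within $v$ of an affine function on $V$, convexity gives $\gamma''(\frac12V)\ll v/|V|$. It follows that $|V|\ll v^a$.

Now let $n=(n_1,n_2)$ be a unit vector and $0<v<1$. Consider the set of $s\in[-2,2]$ for which $n\cdot(s,\gamma(s))$ lies in a given interval of length $v$. If $|n_2|\geq1/10$, this set is a union of at most two intervals, and on each of them $\gamma$ is within $10v$ of an affine function. If $|n_2|<1/10$, then $|n_1+n_2\gamma'|\geq1/2$, since $|\gamma'|\leq4$. In both cases the set has length $O(v^a)$.

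The upper boundary of $K_0$ is an arc of a parabola, for which the bound is $O(v^{1/2})$. Thus $\Lambda(v)\ll v^a$, and Lemma~\ref{cap-lem} gives \eqref{decay} for every translate of $K_0$.

\subsection{The lower bound}

Put $\tau_k=\delta_k^{2/3}$ and $b_k=b-(0,h_k^2)$. We want
\begin{equation}\label{dioph}
 \dist(mb_k,\Z^2)\geq\tau_k^{1/2}/k\qquad\text{for all integers }1\leq m\leq1/\tau_k.
\end{equation}
The set of $b$ in the square for which this fails has area at most $\pi/k^2$. By the Borel--Cantelli lemma, we can fix $b$ so that \eqref{dioph} holds for all large $k$.

Fix such a $k$, and omit the subscript from $N,h,\delta,\tau$ and $\mathcal F$. For $u=r/q\in\mathcal F$, define the linear form
\[
 L_u(z)=q^2z_2-2qrz_1.
\]
Its coefficients are integers, and $L_u(s,2us-u^2)=-r^2$ for every $s$. Let
\[
 E=\{z:|z|\leq10,\ \dist(L_u(z),\tau\Z)\leq5N\delta\ \text{for some }u\in\mathcal F\}.
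\]
Each $u$ contributes area $O(N\delta/\tau)$. Hence
\begin{equation}\label{smallE}
 |E|\ll N^2\delta^{1/3}\ll N^{2-\frac1{3a}}.
\end{equation}

Let $F$ be the set of $x$ with $|x|\leq2$ such that
\begin{equation}\label{good}
 \dist(x-tb_k,\tau\Z^2)\leq\delta\qquad\text{for some }t\in\tau\Z\cap[1,2].
\end{equation}
The unit disc contains $\gg\tau^{-3}=\delta^{-2}$ points of the form $tb_k+\tau j$, with $t$ as above and $j\in\Z^2$. By \eqref{dioph}, these points are separated by at least $\tau^{3/2}/k=\delta/k$. Therefore $|F|\gg k^{-2}$.

Take $x\in F$ and $t$ as in \eqref{good}. For $u=r/q\in\mathcal F$ and $|s-u|\leq h$, consider the point
\[
 z=x+t\big((s,\gamma(s))-b\big)\in x+t\Gamma.
\]
We have $|z|\leq10$. By \eqref{flat},
\[
 |L_u(z)-L_u(x-tb_k)+tr^2|\leq2N\delta.
\]
Here $tr^2\in\tau\Z$, and $L_u(x-tb_k)$ is within $3N\delta$ of $\tau\Z$. Thus $z\in E$.

So $x+t\Gamma$ meets $E$ along all the flat pieces from $\mathcal F$ at once. Choose a smooth function $f$ of compact support with $\mathbf 1_E\leq f\leq1$ and with support of area at most $2|E|$. On $F$ we have
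\[
 Mf\geq2h\,\#\mathcal F\geq c_k/20.
\]
For $k\geq p$, estimates \eqref{smallE} and \eqref{choice} now give
\[
 \frac{\|Mf\|_p}{\|f\|_p}\gg c_k\Big(k^{-2}N^{\frac1{3a}-2}\Big)^{1/p}\geq c_k(k/c_k)^{k/p}\geq k.
\]
Letting $k\to\infty$ proves Theorem~\ref{thm-ex}. \qed

\begin{remark}\rm
Only dilations $t\in[1,2]$ were used. The failure therefore occurs for the local maximal function as well, and for almost every center of dilation $b$ in the square.
\end{remark}

\end{document}
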